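\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}
\def\TV{\mathrm{TV}}
\def\Law{\operatorname{Law}}
\def\Var{\operatorname{Var}}
\newcommand{\scal}[1]{\langle #1\rangle}

\begin{document}

\title{Optimal rate of convergence to equilibrium for hypoelliptic SDEs\\ driven by fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider dissipative SDEs driven by fractional Brownian motion with Hurst parameter $H\in(\frac14,1)$, assuming H\"ormander's condition at a single accessible point. We show that there is a unique stationary solution and that convergence to it in total variation takes place at speed $\exp(-c\,t^{2H})$ if $H\le\frac12$, and at speed $\exp(-c\,(t/\log\log t)^{2-2H}\log t)$ if $H>\frac12$. Both rates are optimal up to the value of $c$. For elliptic systems with $H\le \frac12$, the convergence is exponential.

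The main tool is a splitting of the noise into a Gaussian environment and independent pieces localised in time, which permits a coupling that never conditions on the past.
\end{abstract}

\section{Introduction}

This article is about the speed at which solutions to
\begin{equation}\label{e:SDE}
dX_t=V_0(X_t)\,dt+\sum_{i=1}^dV_i(X_t)\circ dB^i_t\;,\qquad X_0\in\R^n\;,
\end{equation}
approach their stationary regime. The $B^i$ are independent two-sided fractional Brownian motions (fBm), normalised by $\E|B^i_t-B^i_s|^2=|t-s|^{2H}$. We take $H\in(\frac14,1)$, which is the whole range in which fBm has a canonical rough path lift \cite{CQ,FV}. Solutions are not Markovian unless $H=\frac12$. Following Hairer \cite{H05}, we allow $X_0$ to depend on the past of the noise, but not to anticipate its future; see Section~\ref{sec:frame}. We make the following standing assumption.

\begin{assumption}\label{a:basic}
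The $V_i$ are smooth with bounded derivatives of all orders, $V_1,\dots,V_d$ are bounded, and $\scal{x,V_0(x)}\le M_1-M_2|x|^2$ for some $M_1,M_2>0$.
\end{assumption}

Uniqueness of the stationary solution was first obtained in \cite{H05} for non-degenerate additive noise, and then in \cite{HO} for elliptic equations with $H>\frac12$. Write $A_{t,x}$ for the closure of the set of points reached from $x$ at time $t$ when $B$ is replaced by a smooth path. Hairer and Pillai \cite{HP11} proved that, for $H>\frac12$, there is exactly one invariant measure if H\"ormander's condition holds everywhere and $\bigcap_xA_{t,x}\ne\emptyset$ for some $t$. In \cite{HP13} they extended uniqueness to $H>\frac13$ and to coefficients of polynomial growth. These proofs rely on a strong Feller property and give no rate.

To our knowledge, rates were known only for non-degenerate noise. The bound $t^{-1/8+\eps}$ of \cite{H05} was extended to uniformly elliptic multiplicative noise by Fontbona and Panloup \cite{FP} and, for $H>\frac13$, by Deya, Panloup and Tindel \cite{DPT}. Better bounds required additive noise and a drift that is nearly monotone. Panloup and Richard \cite{PR} obtained $\exp(-ct^{\frac23(1-H)-\eps})$ for drifts that are contractive at infinity and nowhere repulsive. Li and Sieber \cite{LS} obtained an exponential rate, allowing a small amount of repulsion.

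We work under a weaker hypothesis than that of \cite{HP11}.

\begin{assumption}\label{a:horm}
There is a point $x_*$, lying in the closure of $\bigcup_{t>0}A_{t,x}$ for every $x\in\R^n$, at which the Lie algebra generated by $\partial_t+V_0,V_1,\dots,V_d$ spans $\R^{n+1}$.
\end{assumption}

For $t\ge16$, set
\[
r_H(t)=\begin{cases}t^{2H}&\text{if }H\le\frac12\;,\\[3pt]
\Bigl(\dfrac{t}{\log\log t}\Bigr)^{2-2H}\log t&\text{if }H>\frac12\;.\end{cases}
\]
We can now state the main theorem.

\begin{theorem}\label{t:main}
Let $H\in(\frac14,1)$ and let Assumptions~\ref{a:basic} and~\ref{a:horm} hold. Then \eqref{e:SDE} has exactly one invariant measure. If $\bar X$ denotes the stationary solution, there are $c,C>0$ such that every solution $X$ satisfies
\begin{equation}\label{e:main}
\bigl\|\Law(X_{t+s})_{s\ge0}-\Law(\bar X_s)_{s\ge0}\bigr\|_\TV\le Ce^{-c\,r_H(t)}+\P\bigl(|X_0|>e^{ct}\bigr)\;,\qquad t\ge16\;.
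\end{equation}
\end{theorem}

The last term is exponentially small as soon as $X_0$ has a moment of some positive order. The function $r_H$ cannot be improved, even under the hypotheses of \cite{HP11} and even for the marginal at a single time.

\begin{theorem}\label{t:sharp}
For every $H\in(\frac14,1)$ there is an equation on $\R^2$ that satisfies Assumption~\ref{a:basic}, H\"ormander's condition at every point and $\bigcap_xA_{1,x}\neq\emptyset$, and there is a deterministic initial condition, such that
\[
\|\Law(X_t)-\Law(\bar X_0)\|_\TV\ge e^{-Cr_H(t)}
\]
for some $C$ and all large $t$. If $H>\frac12$, the equation can be taken to be elliptic.
\end{theorem}

Here, elliptic means that the matrix $V(x)=(V_1(x),\dots,V_d(x))$ has rank $n$ for every $x$. This implies Assumption~\ref{a:horm}. The next result settles the remaining elliptic case.

\begin{theorem}\label{t:ell}
If $H\in(\frac14,\frac12]$, Assumption~\ref{a:basic} holds and \eqref{e:SDE} is elliptic, then \eqref{e:main} holds with $r_H(t)$ replaced by $t$.
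\end{theorem}

\begin{remark}
There is no conflict with the long memory of $B$, since the laws in \eqref{e:main} are averaged over the past of the noise. Conditionally on that past, one expects only algebraic rates, see \cite{LS}. We neither use nor prove the strong Feller property.
\end{remark}

\begin{remark}
If $V_1,\dots,V_d$ are constant, no lift is needed. The facts (R1)--(R3) below then hold with the ordinary H\"older seminorm for any $\gamma<H$, so our proofs of Theorems~\ref{t:main} and~\ref{t:ell} also cover $H\in(0,\frac14]$.
\end{remark}

The couplings of \cite{H05,FP,DPT} are adapted to the noise, so that every attempt leaves a memory which has to fade before the next one. We instead write $B$ as the sum of a Gaussian process $\tilde B$ and of independent pieces living on disjoint blocks of time, and we freeze the whole path of $\tilde B$. What is left is a Markov chain in a random environment, in the spirit of \cite{GR,LR}, which can be coupled at no later cost. The covariance of the noise decays like $|s|^{2H-2}$ and its inverse like $|s|^{-2H}$. The slower of the two decays limits the number of effectively independent blocks in $[0,t]$, and this explains the powers of $t$ in $r_H$.

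To decouple the blocks of the environment, we use an inequality of Chen, Dafnis and Paouris \cite{CDP}. The passage from controllability to a minorisation is modelled on the Markovian arguments of \cite{AKSS,Sh}; see also \cite{KS} for bounded stationary noises. The factor $\log t$ in $r_H$ has the same origin as in the persistence problem studied in \cite{DM}.

Section~\ref{sec:prelim} fixes the framework and lists the results that we quote. Section~\ref{sec:bounds} contains a pathwise Lyapunov bound, and Section~\ref{sec:noise} the splitting of the noise. In Section~\ref{sec:block} we estimate the probability of coupling on one block. Theorems~\ref{t:main} and~\ref{t:ell} are proved in Section~\ref{sec:conv}, and Theorem~\ref{t:sharp} in Section~\ref{sec:sharp}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General framework}\label{sec:frame}

Write $\theta_tw=w_{t+\cdot}-w_t$, and let $B^-$ be the restriction of $B$ to $\R_-$.

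\begin{definition}
A \emph{solution} is a pair $(X,B)$ such that $B$ is a two-sided fBm, $X$ solves \eqref{e:SDE} on $\R_+$, and $X_0$ is conditionally independent of $B$ given $B^-$.
\end{definition}

The law of a solution is determined by the law $\mu$ of $(X_0,B^-)$, which is the generalised initial condition of \cite{H05,HO}. If $(X,B)$ is a solution, then so is $(X_{t+\cdot},\theta_tB)$. When its law does not depend on $t$, the solution is \emph{stationary} and $\mu$ is an \emph{invariant measure}. We will prove that $\mu$ itself is unique, and not only the law of $X$ as in \cite{HP11}.

\subsection{Rough differential equations}

Fix $\gamma\in(\frac14,H\wedge\frac13)$. Call a continuous path $w$ on an interval $I$ with integer endpoints \emph{admissible} if the step-three lifts of its dyadic piecewise linear interpolations converge in the $\gamma$-H\"older rough path metric. Let $\|w\|_I$ be the homogeneous $\gamma$-H\"older norm of the limit, with $\|w\|_I=\infty$ if $w$ is not admissible, and set $N_j(w)=\|w\|_{[j,j+1]}$. We use the following facts from \cite[Chs.~9--12 and~15]{FV}.

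\begin{itemize}
\item[(R1)] An fBm is almost surely admissible, and its lift is almost surely unchanged if the grid is translated. One has $\E\exp(\eta N_0(B)^2)<\infty$ for some $\eta>0$. By the support theorem, $\P(\|B\|_{[0,L]}\le\eps)>0$ for all $L$ and $\eps>0$.
\item[(R2)] Suppose that all vector fields are bounded with bounded derivatives. For admissible $w$, the solutions driven by the interpolations of $w$ converge. The limit and its derivative in the initial condition depend continuously on the initial condition and on the lift. Adding a piecewise linear path with dyadic breakpoints to $w$ preserves admissibility.
\item[(R3)] Let $W_0$ and $W$ be bounded in $C^4$, let $w$ be piecewise linear with dyadic breakpoints, and let $\dot x=mW_0(x)+W(x)\dot w$ with $m\ge0$. If $[s,s+\tau]\subset[0,1]$ and $\nu:=m\tau+N_0(w)\tau^\gamma\le1$, then
\[
|x_{s+\tau}-x_s-m\tau W_0(x_s)-W(x_s)(w_{s+\tau}-w_s)|\le C\nu^2\;,
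\]
where $C$ depends on the vector fields only through their $C^4$ norms.
\end{itemize}

We denote by $\Phi_t(x,w)$ the solution to \eqref{e:SDE} defined as the limit in (R2). Lemma~\ref{l:lyap} shows that this limit exists although $V_0$ is unbounded. It is the Young solution when $H>\frac12$. For non-admissible $w$ we set $\Phi_t(x,w)=x$.

\subsection{Notations and Gaussian inequalities}

We use the convention $\|\mu-\nu\|_\TV=\sup_A|\mu(A)-\nu(A)|$ and write $|A|$ for Lebesgue measure. The constants $c,C>0$ may change from line to line and depend only on $H$, $\gamma$ and the vector fields.

For $|a|<\frac12$ and $f$ piecewise smooth with compact support, set $|f|_a^2=\int|y|^{2a}|\hat f(y)|^2\,dy$. The norms $|\cdot|_a$ and $|\cdot|_{-a}$ are dual to each other. By \cite{St} and scaling, one has for every interval $I$
\begin{equation}\label{e:cut}
|f\one_I|_a\le C_a|f|_a\;.
\end{equation}
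Put $\alpha=H-\frac12$. Then $\Var\int f\,dB=c_H|f|_{-\alpha}^2$. Hence the path $h_u=\int_0^\cdot u_s\,ds$ has Cameron--Martin norm at most $C|u|_\alpha$, for $B$ as well as for its restriction to any interval.

If $Z$ is a centred Gaussian process and $h$ has Cameron--Martin norm $\|h\|$, then the Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:CM}
\P(Z+h\in A)^2\le e^{\|h\|^2}\,\P(Z\in A)\;.
\end{equation}

\begin{theorem}[{\cite[Thm~1]{CDP}}]\label{t:CDP}
Let $Z_1,\dots,Z_M$ be continuous, centred and jointly Gaussian processes. Let $\Sigma$ be their joint covariance and $D$ its block diagonal part. For measurable $f_k\ge0$ and $\Lambda,\lambda>0$,
\begin{align}
\Sigma\le\Lambda D&\quad\Longrightarrow\quad\E\prod_kf_k(Z_k)\le\prod_k\bigl(\E f_k(Z_k)^\Lambda\bigr)^{1/\Lambda}\;,\label{e:up}\\
\Sigma\ge\lambda D&\quad\Longrightarrow\quad\E\prod_kf_k(Z_k)\ge\prod_k\bigl(\E f_k(Z_k)^\lambda\bigr)^{1/\lambda}\;.\label{e:low}
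\end{align}
\end{theorem}

The statement in \cite{CDP} is finite-dimensional. To extend it, truncate $f_k$, replace $f_k(Z_k)$ by its conditional expectation given finitely many values of $Z_k$, and use martingale convergence.

\section{Estimates on the solutions}\label{sec:bounds}

Bounds of the following kind were obtained in \cite{HO} for $H>\frac12$ and in \cite{DPT} for $H>\frac13$. We give a short proof which covers $H>\frac14$.

\begin{lemma}\label{l:lyap}
There is $\kappa>0$ such that, for admissible $w$ and $t\in[0,1]$,
\[
|\Phi_t(x,w)|\le e^{-\kappa t}|x|+C(1+N_0(w))^{1/\gamma}\;.
\]
\end{lemma}

\begin{proof}
It suffices to treat piecewise linear $w$. Indeed, the bound then confines the approximating solutions to a fixed ball, so that we can truncate $V_0$ and apply (R2).

Write $X_t=\Phi_t(x,w)$, $N=N_0(w)$ and $m_0=K(1+N)^{1/\gamma}$. We will choose $\eps$ small and then $K$ large. Suppose that $m=|X_s|\ge m_0$ and put $\tau=\eps/m$. If $K$ is large, then $N\tau^\gamma\le\eps^2$. On the ball of radius $2$ around $X_s$, the field $V_0/m$ agrees with a field whose $C^4$ norm is bounded by a fixed constant. For small $\eps$, (R3) therefore shows that $X$ stays within distance $1$ of $X_s$ on $[s,s+\tau]\cap[0,1]$. If $s+\tau\le1$, it also gives
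\[
|X_{s+\tau}-X_s-\tau V_0(X_s)|\le C\eps^2\;.
\]
For $m^2\ge2M_1/M_2$, dissipativity yields $|X_s+\tau V_0(X_s)|^2\le m^2-M_2\eps m+C\eps^2$. With $\kappa=M_2/4$ and $\eps$ small, we conclude that
\begin{equation}\label{e:step}
|X_{s+\tau}|\le m-\kappa\eps\le e^{-\kappa\tau}|X_s|\;.
\end{equation}

Now let $|X_t|>m_0$. Let $s_0$ be the last time before $t$ at which $|X|\le m_0$, or $s_0=0$ if there is none. Set $s_{j+1}=s_j+\eps/|X_{s_j}|$, and let $s_J$ be the last of these times in $[s_0,t]$. By \eqref{e:step}, $|X_{s_J}|\le e^{-\kappa(s_J-s_0)}|X_{s_0}|$. Moreover $|X_t|\le|X_{s_J}|+1$ and $|X_{s_J}|(1-e^{-\kappa(t-s_J)})\le\kappa\eps\le1$. Thus
\[
|X_t|\le e^{-\kappa(t-s_0)}|X_{s_0}|+2\le e^{-\kappa t}|x|+m_0+2\;.\qedhere
\]
\end{proof}

Put $\varrho=e^{-\kappa\gamma}$ and $S_j(w)=(1-\varrho)\sum_{i=0}^{j-1}\varrho^iN_{j-1-i}(w)^2$. Then $N_{j-1-i}^{1/\gamma}\le Ce^{\kappa i/2}S_j^{1/(2\gamma)}$. Iterating Lemma~\ref{l:lyap}, we find a constant $C_1$ such that, for integers $j\ge0$,
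\begin{equation}\label{e:iter}
|\Phi_j(x,w)|\le e^{-\kappa j}|x|+C_1(1+S_j(w))^{1/(2\gamma)}\;.
\end{equation}

\section{Splitting of the noise}\label{sec:noise}

Given positive integers $t_1$, $\ell$, $M$ and $\Delta\ge2$, consider the \emph{blocks}
\[
I_k=[t_k,t_k+\ell]\;,\qquad t_k=t_1+(k-1)\Delta\ell\;,\qquad k=1,\dots,M\;.
\]
No constant in this section depends on these four integers. The following lemma is proved in the appendix.

\begin{lemma}\label{l:bessel}
Let $|a|<\frac12$ and $\Lambda_a=1+|a|\sum_{j=1}^M(j\Delta)^{-1-2a}$. If each $f_k$ is supported in $I_k$ and $f$ is arbitrary, then
\[
\Bigl|\sum_kf_k\Bigr|_a^2\le C_a\Lambda_a\sum_k|f_k|_a^2\;,\qquad\sum_k|f\one_{I_k}|_{-a}^2\le C_a\Lambda_a|f|_{-a}^2\;.
\]
\end{lemma}

We have $\Lambda_{-\alpha}\le CM^{(2H-1)_+}$. By the first bound, we can therefore fix
\begin{equation}\label{e:Lambda}
\Lambda=CM^{(2H-1)_+}
\end{equation}
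such that the processes $\theta_{t_k}B|_{[0,\ell]}$ satisfy $\Sigma\le\frac12\Lambda D$.

\begin{lemma}\label{l:count}
There are $\eta_0,C_0>0$ such that, for all $b,q>0$,
\[
\P\bigl(\#\{k:S_{t_k}(B)>b\}\ge qM\bigr)\le\exp\bigl(-(\eta_0qb-C_0)M/\Lambda\bigr)\;.
\]
\end{lemma}

\begin{proof}
By (R1), we can choose $\eta_0$ such that $C_0=\log\E\exp(\eta_0N_0^2)$ is finite. For fixed $i$, the variable $N_{t_k-1-i}$ is a function of the increments of $B$ on the translated block $I_k-1-i$. Jensen's inequality and \eqref{e:up} thus give
\[
\E\exp\Bigl(\frac{\eta_0}\Lambda\sum_kS_{t_k}\Bigr)\le(1-\varrho)\sum_{i\ge0}\varrho^i\,\E\exp\Bigl(\frac{\eta_0}\Lambda\sum_kN_{t_k-1-i}^2\Bigr)\le e^{C_0M/\Lambda}\;.
\]
The claim follows from Markov's inequality.
\end{proof}

\begin{definition}
A \emph{splitting} is a representation of fBm as
\begin{equation}\label{e:split}
B_s=\tilde B_s+\sum_{k=1}^M\xi_k\bigl((s-t_k)_+\wedge\ell\bigr)\;,\qquad s\in\R\;,
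\end{equation}
where $\tilde B,\xi_1,\dots,\xi_M$ are independent continuous centred Gaussian processes. The $\xi_k$ are copies of a process $\xi$ on $[0,\ell]$ whose covariance is at most half that of fBm. We call $\omega_k=\theta_{t_k}\tilde B|_{[0,\ell]}$ the \emph{environment} of the $k$th block.
\end{definition}

For any splitting, $\omega_k+\xi_k$ is an fBm on $[0,\ell]$. The covariance of $\tilde B$ is at most that of $B$, and on each block it is at least half of it. The $\omega_k$ therefore satisfy $\Sigma\le\Lambda D$.

To construct a splitting, it is enough to check that for every step function $f$
\begin{equation}\label{e:crit}
\sum_k\Var\int_0^\ell f(t_k+s)\,d\xi(s)\le\tfrac12\Var\int f\,dB\;.
\end{equation}
Indeed, the difference between the covariance of $B$ and that of the sum in \eqref{e:split} is then positive semidefinite. It defines a process $\tilde B$, which is continuous by Kolmogorov's criterion.

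\begin{proposition}\label{p:split}
Let $\Delta=2\lceil M^{1/(2H)-1}\rceil$. There is a splitting in which $\xi$ is $\sigma$ times an fBm, where $\sigma>0$ depends only on $H$.
\end{proposition}

\begin{proof}
If $H\ge\frac12$, then $\Lambda_\alpha\le C$. If $H<\frac12$, then $\Lambda_\alpha\le1+CM^{1-2H}\Delta^{-2H}\le C$ by the choice of $\Delta$. The second bound of Lemma~\ref{l:bessel} gives \eqref{e:crit} for small $\sigma$.
\end{proof}

For $H\ge\frac12$ this choice is simply $\Delta=2$. For $H<\frac12$ the blocks are sparse, but this can be avoided if $\xi$ returns to zero at the end of the block. Given a function $u$ on $[0,L]$ with $L\le\ell$, let $\bar h_u(s)=h_u((s-\ell+L)_+)$. This is the path $h_u$ moved to the end of $[0,\ell]$.

\begin{proposition}\label{p:bridge}
Let $\Delta=2$, and let $e_1,\dots,e_J\colon[0,L]\to\R^d$ be step functions with zero integral. There is a splitting with $\xi=\sigma\sum_j\zeta_j\bar h_{e_j}$, where the $\zeta_j$ are independent standard Gaussians and $\sigma>0$ depends only on $H$ and the $e_j$.
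\end{proposition}

\begin{proof}
Let $e_{k,j}$ be the translate of $e_j$ to the end of $I_k$. For $k\ne k'$, we integrate by parts in both variables in the formula \eqref{e:kernel} of the appendix. Since the $e_j$ have zero integral, this gives $|\scal{e_{k,i},e_{k',j}}_\alpha|\le C|k-k'|^{-2-2H}$, which is summable. Hence $|\sum\beta_{k,j}e_{k,j}|_\alpha^2\le C\sum\beta_{k,j}^2$ for all real $\beta_{k,j}$. By duality, $\sum_{k,j}(\int f\cdot e_{k,j})^2\le C|f|_{-\alpha}^2$, and \eqref{e:crit} follows for small $\sigma$.
\end{proof}

\section{Overlap of the conditional laws}\label{sec:block}

From now until the end of Section~\ref{sec:conv}, Assumption~\ref{a:horm} is in force.

\subsection{Control argument}

\begin{proposition}\label{p:control}
For every $R_0>0$ there are an integer $L$, constants $\eps,c>0$, a ball $U$ and a probability measure $\mathfrak m$ with the following properties. The measure $\mathfrak m$ is supported in a bounded subset of a finite-dimensional space $\mathcal V$ of dyadic step functions on $[0,L]$. For $|x|\le R_0$, $\|w\|_{[0,L]}\le\eps$ and every Borel set $A$,
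\[
\int\one_A\bigl(\Phi_L(x,w+h_u)\bigr)\,\mathfrak m(du)\ge c\,|A\cap U|\;.
\]
If \eqref{e:SDE} is elliptic, one can moreover ensure that all elements of $\mathcal V$ have zero integral.
\end{proposition}

\begin{proof}
Let $\varphi_T(x,u)$ be the endpoint of the solution to $\dot x_s=V_0(x_s)+V(x_s)u_s$ with $x_0=x$. It is a $C^1$ function of $(x,u)\in\R^n\times L^2$. With $J_{s,T}$ the Jacobian of the flow,
\[
D_u\varphi_T\,v=\int_0^TJ_{s,T}V(x_s)v_s\,ds\;.
\]
Call $u$ \emph{regular} if this map is onto. Regularity is preserved when other controls are inserted before or after $u$.

For $p\in\R^n$ put $p_s=J_{s,T}^*p$. Then $\frac d{ds}\scal{p_s,W(x_s)}=\scal{p_s,[V_0+Vu_s,W](x_s)}$ for every vector field $W$. Since $V_0+Vu_s$ commutes with itself, it follows that
\begin{equation}\label{e:ham}
V(x_s)^*p_s\text{ is constant in $s$}\quad\Longrightarrow\quad\scal{p_s,V_0(x_s)}\text{ is constant in $s$}\;.
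\end{equation}

\emph{Step 1: regular controls near $x_*$.} The fields $F_{\bar u}=\partial_t+V_0+V\bar u$ with $\bar u\in\R^d$ generate a Lie algebra of full rank near $(0,x_*)\in\R^{n+1}$. Krener's construction (\cite{Kr}, see the proof of \cite[Thm~8.1]{AS}) provides $\bar u_0,\dots,\bar u_n$ such that, for $x=x_*$, the map
\[
\Psi_x(\tau)=e^{\tau_nF_{\bar u_n}}\circ\dots\circ e^{\tau_0F_{\bar u_0}}(0,x)
\]
has an invertible differential at some point of $(0,\infty)^{n+1}$. Let $(T_0,z)$ be the image of this point. By the implicit function theorem, there are a neighbourhood $O$ of $x_*$ and an open interval $\mathcal T\ni T_0$ with the following property. For $x\in O$ and $T\in\mathcal T$, there is $\tau\in(0,\infty)^{n+1}$ such that $\Psi_x(\tau)=(T,z)$ and $D\Psi_x(\tau)$ is invertible.

The corresponding step control is regular. Indeed, if $p$ annihilates the range of $D_u\varphi_T$, then $V(x_s)^*p_s=0$, so $\scal{p_s,V_0(x_s)}$ equals a constant $E$ by \eqref{e:ham}. If $s$ is the end of the $j$th step, then $\partial_{\tau_j}\Psi_x=(1,J_{s,T}(V_0+V\bar u_j)(x_s))$. All these vectors are annihilated by $(-E,p)$, which forces $p=0$.

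\emph{Step 2: a common time.} Every point can be steered into $O$, and the same control works in a neighbourhood of that point. In particular, $z$ can be steered to itself by a regular control in any time belonging to some open interval. By concatenation, this is possible in any sufficiently large time. By compactness, there is an integer $L$ such that every $x$ with $|x|\le R_0$ can be steered to $z$ in time exactly $L$ by a regular control.

\emph{Step 3: the minorisation.} Fix such a point $x$ and such a control $u$. Choose dyadic step functions $v_1,\dots,v_n$ whose images under $D_u\varphi_L$ form a basis. We may assume that $u$ is a dyadic step function: approximate it by one and correct the endpoint within the span of the $v_j$, using the implicit function theorem. Consider the map
\[
\R^n\ni\zeta\mapsto\Phi_L(y,w+h_{u+\zeta\cdot v})\;.
\]
Regard $\zeta$ as an additional state variable, truncate the vector fields away from the reference trajectory, and apply (R2) on each interval on which $u$ and the $v_j$ are constant. This shows that, as $y\to x$ and $\|w\|_{[0,L]}\to0$, the map converges in $C^1$ near $\zeta=0$ to $\varphi_L(x,u+\zeta\cdot v)$.

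By the inverse function theorem, there are balls $Q\ni0$ and $U_x\ni z$ such that, for $y$ near $x$ and $w$ small, the map is injective on $Q$, has uniformly bounded Jacobian there, and sends $Q$ onto a set containing $U_x$. The image of the uniform law on $Q$ then dominates a fixed multiple of Lebesgue measure on $U_x$. Cover $\{|x|\le R_0\}$ by finitely many such neighbourhoods, and let $\mathfrak m$ be the average of the corresponding laws of $u+\zeta\cdot v$.

\emph{Step 4: the elliptic case.} Let $\mathcal C$ be the set of $\bar u\in\R^d$ such that $V_0(y)+V(y)\bar u=0$ for some $y$. We claim that $0$ lies in the interior of the convex hull of $\mathcal C$.

If not, there is $e\neq0$ with $\scal{e,\bar u}\ge0$ on $\mathcal C$. For each $y$, the solutions $\bar u$ form a translate of $\ker V(y)$, so $e\perp\ker V(y)$. Thus $e=V(y)^*\psi(y)$ for a continuous and nowhere vanishing field $\psi$, and $\scal{\psi,V_0}\le0$ everywhere. For small $\lambda>0$, the field $\lambda\psi-V_0$ points outwards on a large sphere, so it has a zero by Brouwer's theorem. At this zero $\scal{\psi,V_0}=\lambda|\psi|^2>0$, which is a contradiction.

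Pick $\bar u_0,\dots,\bar u_m\in\mathcal C$ whose convex hull contains $0$ in its interior, with corresponding points $y_0,\dots,y_m$. By ellipticity, we can steer $x$ through $y_0,\dots,y_m$ to $z=0$ along straight segments in time $m+2$, with a control that is bounded uniformly in $|x|\le R_0$. At each $y_j$, insert a pause of length $\tau_j>0$ with control $\bar u_j$. If $L$ is a large integer, then for every such $x$ the $\tau_j$ can be chosen so that the total time is $L$ and the total control $u$ has zero integral.

Suppose that $p$ annihilates $D_u\varphi_L\,v$ for all $v$ with zero integral. Then $V(x_s)^*p_s$ equals a constant vector $e$, and $\scal{p_s,V_0(x_s)}$ is constant by \eqref{e:ham}. During the $j$th pause, the latter equals $-\scal{e,\bar u_j}$. Since the $\bar u_j$ affinely span $\R^d$, we get $e=0$, and then $p=0$ by ellipticity. Step~3 can therefore be carried out within the space of controls with zero integral.
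\end{proof}

\subsection{Bounds on one block}

With $C_1$ as in \eqref{e:iter}, we apply Proposition~\ref{p:control} once and for all with
\[
R_0=1+C_1\bigl(1+2\,\E N_0(B)^2\bigr)^{1/(2\gamma)}\;.
\]
Given a parameter $b\ge2$, set
\begin{equation}\label{e:ell}
R=1+C_1(1+b)^{1/(2\gamma)}\;,\qquad\ell=L+\lceil\kappa^{-1}\log R\rceil\le C\log b\;.
\end{equation}
It is essential that no constant below depends on $b$. Define
\[
G=\bigl\{w\in C([0,\ell],\R^d):\ S_{\ell-L}(w)\le2\,\E N_0(B)^2,\ \ \|w\|_{[\ell-L,\ell]}\le\eps\bigr\}\;.
\]
For an fBm, the first condition has probability at least $\frac12$. By (R1), the second has a positive probability which does not depend on $\ell$. By \eqref{e:cut}, the increments on $[0,\ell-L]$ and on $[\ell-L,\ell]$ satisfy $\Sigma\ge cD$. Hence \eqref{e:low} provides $p_*>0$, independent of $b$, such that
\begin{equation}\label{e:pstar}
\P(B\in G)\ge p_*\;.
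\end{equation}

We use either the splitting of Proposition~\ref{p:split} or, in the elliptic case, that of Proposition~\ref{p:bridge} with $(e_j)$ a basis of $\mathcal V$. For a fixed path $\omega$, let
\[
P_\omega(x,\cdot\,)=\Law\bigl(\Phi_\ell(x,\omega+\xi)\bigr)\;,\qquad g(\omega)=\P(\omega+\xi\in G)\;.
\]

\begin{lemma}\label{l:overlap}
There is $c_0\in(0,1]$ such that, with $\delta(\omega)=c_0\,g(\omega)^2$,
\[
\|P_\omega(x,\cdot\,)-P_\omega(y,\cdot\,)\|_\TV\le1-\delta(\omega)\qquad\text{for all $\omega$ and all $|x|,|y|\le R$}\;.
\]
\end{lemma}

\begin{proof}
For both splittings, the paths $\bar h_u$ with $u\in\operatorname{supp}\mathfrak m$ have Cameron--Martin norms for $\xi$ that are bounded independently of $\ell$. By \eqref{e:CM},
\[
\P\bigl(\Phi_\ell(x,\omega+\xi+\bar h_u)\in A\bigr)\le CP_\omega(x,A)^{1/2}\;.
\]
If $w=\omega+\xi\in G$, then $|\Phi_{\ell-L}(x,w)|\le R_0$ by \eqref{e:iter} and \eqref{e:ell}. Integrating in $u$ and applying Proposition~\ref{p:control} on $[\ell-L,\ell]$, we obtain $P_\omega(x,A)^{1/2}\ge c\,|A\cap U|\,g(\omega)$. Consequently,
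\[
P_\omega(x,A^c)+P_\omega(y,A)\ge c\bigl(|A^c\cap U|^2+|A\cap U|^2\bigr)g(\omega)^2\ge c_0\,g(\omega)^2\;.\qedhere
\]
\end{proof}

The next lemma is a form of Borell's reverse hypercontractivity \cite{Bo}.

\begin{lemma}\label{l:neg}
For the splitting of Proposition~\ref{p:split}, there is $\eta_1>0$ such that $\E\,\delta(\omega_k)^{-\eta_1}\le C$.
\end{lemma}

\begin{proof}
Let $\rho=\sqrt{1-\sigma^2}$. The processes $\omega_k/\rho$ and $\omega_k+\xi_k$ are two fBms with correlation $\rho$, so they satisfy $\Sigma\ge(1-\rho)D$. For $v>0$, let $P=\P(g(\omega_k)\le v)$. By \eqref{e:low} and \eqref{e:pstar},
\[
vP\ge\P\bigl(g(\omega_k)\le v,\ \omega_k+\xi_k\in G\bigr)\ge(Pp_*)^{1/(1-\rho)}\;.
\]
Thus $P\le p_*^{-1/\rho}v^{(1-\rho)/\rho}$, and the claim follows.
\end{proof}

\section{Convergence to the stationary solution}\label{sec:conv}

\subsection{Coupling argument}

Let $(X,B)$ and $(X',B')$ be two solutions. Denote by $d_t$ the total variation distance between the laws of $(X_{t+s},B_{t+s}-B_t)_{s\ge0}$ and $(X'_{t+s},B'_{t+s}-B'_t)_{s\ge0}$, and set
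\[
\mathcal R_t=\P(|X_0|>e^{\kappa t/2})+\P(|X_0'|>e^{\kappa t/2})\;.
\]
We take $t\ge4$ and $t_1=\lceil t/2\rceil$, and we require $M\Delta\ell\le t/4$, so that all blocks lie in $[t/2,t]$.

\begin{proposition}\label{p:couple}
For both splittings and all $q,\delta_0>0$,
\[
d_t\le e^{-q\delta_0M}+\P\bigl(\#\{k:\delta(\omega_k)\ge\delta_0\}<3qM\bigr)+2e^{-(\eta_0qb-C_0)M/\Lambda}+\mathcal R_t\;.
\]
\end{proposition}

\begin{proof}
We construct both solutions over the same $\tilde B$. First sample $\tilde B$. Then sample $X_0$ and $X_0'$ from their prescribed conditional laws given the past $\tilde B^-$, independently of the rest of $\tilde B$.

Next we construct pairs $(\xi_k,\xi'_k)$ recursively, and define $B$ and $B'$ from them by \eqref{e:split}. Let $\mathcal G_k$ be generated by $\tilde B$, $X_0$, $X_0'$ and the pairs with index less than $k$. The points $X_{t_k}$ and $X'_{t_k}$ are $\mathcal G_k$-measurable. Conditionally on $\mathcal G_k$, we give each of $\xi_k$ and $\xi_k'$ the law of $\xi$. If $X_{t_k}=X'_{t_k}$, we take $\xi_k=\xi_k'$. Otherwise we couple them in such a way that $(X_{t_k+\ell},X'_{t_k+\ell})$ is a maximal coupling of $P_{\omega_k}(X_{t_k},\cdot\,)$ and $P_{\omega_k}(X'_{t_k},\cdot\,)$. This is possible by choosing the maximal coupling measurably and disintegrating the law of $\xi$ over the endpoint.

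Each of the sequences $(\xi_k)$ and $(\xi_k')$ is i.i.d.\ and independent of $(\tilde B,X_0,X_0')$, and $B^-=(B')^-=\tilde B^-$. Both $(X,B)$ and $(X',B')$ therefore have the correct laws. Outside the blocks, $B$ and $B'$ have the same increments. If the solutions agree at the end of some block, they thus agree forever after. With $F_k=\{X_{t_k+\ell}\ne X'_{t_k+\ell}\}$, it follows that $d_t\le\P(F_M)$.

Let $F_0$ be the whole space and set
\[
\pi_k=\delta(\omega_k)\,\one\{|X_{t_k}|\le R,\ |X'_{t_k}|\le R\}\;.
\]
This variable is $\mathcal G_k$-measurable, and $\P(F_k\mid\mathcal G_k)\le e^{-\pi_k}\one_{F_{k-1}}$ by Lemma~\ref{l:overlap}. By induction, $\E[\one_{F_M}\exp(\sum_k\pi_k)]\le1$, so that
\[
\P(F_M)\le e^{-q\delta_0M}+\P\Bigl(\sum_k\pi_k<q\delta_0M\Bigr)\;.
\]
If $|X_0|\le e^{\kappa t/2}$ and $S_{t_k}(B)\le b$, then $|X_{t_k}|\le R$ by \eqref{e:iter}, and similarly for $X'$. Hence $\sum_k\pi_k\ge q\delta_0M$ provided that the following three conditions hold: both initial conditions are bounded by $e^{\kappa t/2}$; at least $3qM$ indices satisfy $\delta(\omega_k)\ge\delta_0$; and each of $S_{t_k}(B)$ and $S_{t_k}(B')$ exceeds $b$ for fewer than $qM$ indices. We conclude by Lemma~\ref{l:count}.
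\end{proof}

\subsection{Proof of the main result, Theorem~\ref{t:main}}

We use the splitting of Proposition~\ref{p:split}. By \eqref{e:up} and Lemma~\ref{l:neg}, $\E\prod_k\delta(\omega_k)^{-\eta_1/\Lambda}\le C^{M/\Lambda}$. Since $\delta\le1$, Markov's inequality gives
\[
\P\bigl(\#\{k:\delta(\omega_k)<e^{-b}\}\ge M/4\bigr)\le\exp\bigl(-(\eta_1b/4-C)M/\Lambda\bigr)\;.
\]
Apply Proposition~\ref{p:couple} with $q=\frac14$ and $\delta_0=e^{-b}$. We find a constant $b_0$ such that, for all $b\ge b_0$,
\begin{equation}\label{e:param}
d_t\le\exp(-Me^{-b}/4)+3\exp(-cbM/\Lambda)+\mathcal R_t\;.
\end{equation}
It remains to choose $b$ and $M$ for large $t$.

If $H\le\frac12$, take $b=b_0$ and $M=\lfloor(t/(16\ell))^{2H}\rfloor$. Since $\Delta\le4M^{1/(2H)-1}$, we have $M\Delta\ell\le t/4$. Both $\ell$ and $\Lambda$ are constants, so both exponents in \eqref{e:param} are of order $t^{2H}$.

If $H>\frac12$, take $b=(H-\frac12)\log t$ and $M=\lfloor t/(8\ell)\rfloor$. Then $\ell\le C\log\log t$ by \eqref{e:ell}. By \eqref{e:Lambda},
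\[
bM/\Lambda\ge c\,M^{2-2H}\log t\ge c\,r_H(t)\;,\qquad Me^{-b}\ge\frac{c\,t^{3/2-H}}{\log\log t}\ge c\,r_H(t)\;,
\]
where the last inequality holds because $\frac32-H>2-2H$. In both cases, any two solutions satisfy
\begin{equation}\label{e:two}
d_t\le Ce^{-c\,r_H(t)}+\mathcal R_t\;,\qquad t\ge16\;.
\end{equation}

\emph{Existence.} Let $X_0=0$. By Section~\ref{sec:bounds} and (R1), $\sup_t\E|X_t|<\infty$. Applying \eqref{e:two} to $(X,B)$ and to its time shifts shows that the laws of $(X_{t+s},B_{t+s}-B_t)_{s\ge0}$ are Cauchy in total variation as $t\to\infty$. For every $T$, the law of $(X_t,\theta_tB|_{[-T,\infty)})$ therefore converges in total variation. The limits are consistent and define a pair $(\bar X_0,\bar B)$, where $\bar B$ is an fBm and $\E|\bar X_0|<\infty$.

Since the law of $\theta_tB$ does not depend on $t$, approximation in $L^1$ gives
\[
\E f(X_t)F(\theta_tB)\to\E f(\bar X_0)F(\bar B)
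\]
for all bounded measurable $f$ and $F$. The left-hand side is unchanged if $F$ is replaced by its conditional expectation given the past, so the same holds for the right-hand side. Thus $\bar X=\Phi(\bar X_0,\bar B)$ is a solution. It is stationary, because convergence in total variation is preserved by the measurable map $(x,w)\mapsto(\Phi_s(x,w),\theta_sw)$.

\emph{Uniqueness.} For two stationary solutions, $d_t$ is constant and tends to $0$ by \eqref{e:two}. Hence $d_0=0$, and the laws of $(X_T,\theta_TB|_{[-T,0]})$ agree for every $T$. By stationarity, the two invariant measures coincide.

Finally, \eqref{e:main} follows from \eqref{e:two} with $X'=\bar X$, since $\P(|\bar X_0|>e^{\kappa t/2})\le Ce^{-\kappa t/2}$.\qed

\subsection{Proof of Theorem~\ref{t:ell}}

We use the splitting of Proposition~\ref{p:bridge} with $M=\lfloor t/(8\ell)\rfloor$. Since $H\le\frac12$, $\Lambda$ is a constant. As $\omega_k+\xi_k$ is an fBm, \eqref{e:pstar} gives $\E g(\omega_k)\ge p_*$. With $\delta_0=c_0p_*^2/4$, it follows that $\P(\delta(\omega_k)\ge\delta_0)\ge p_*/2$.

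Let $\mathcal N$ be the number of indices with $\delta(\omega_k)\ge\delta_0$. By \eqref{e:up}, $\E e^{-\mathcal N/\Lambda}\le(1-p_*/4)^{M/\Lambda}$, whence
\[
\P(\mathcal N<p_*M/8)\le e^{-p_*M/(8\Lambda)}\;.
\]
Apply Proposition~\ref{p:couple} with $q=p_*/24$ and with $b$ a constant such that $\eta_0qb\ge C_0+1$. Then $\ell$ is a constant too, and $d_t\le Ce^{-ct}+\mathcal R_t$. Taking $X'=\bar X$ completes the proof.\qed

\section{Optimality of the rate}\label{sec:sharp}

In this section we prove Theorem~\ref{t:sharp}.

\subsection{The case $H\le\frac12$}

We use polar coordinates $(r,\vartheta)$ on $\R^2$ and choose three smooth functions of $r$. The function $f$ vanishes near $0$ and equals $2-r$ for $r\ge\frac12$. The function $\chi$ has compact support in $(0,\infty)$ and equals $1$ on $[1,3]$. The function $\psi$ vanishes exactly on $[1,3]$ and equals $1$ near $0$ and near $\infty$. Set
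\[
V_0=f\,\partial_r\;,\quad V_1=\chi\,\partial_\vartheta\;,\quad V_2=\chi\,(r-1)(3-r)\,\partial_r\;,\quad V_3=\psi\,\partial_{x_1}\;,\quad V_4=\psi\,\partial_{x_2}\;.
\]
Assumption~\ref{a:basic} holds. The system is elliptic away from the circles $r=1$ and $r=3$, and on these circles $V_1$ and $[V_0,V_2]=2\partial_r$ span $\R^2$. Within each component of the complement of the circles one can move at any speed, and the drift crosses both circles into the annulus $\{1<r<3\}$. Every point can therefore be steered to $(r,\vartheta)=(2,0)$ in time $1$.

Start at this point. On the closed annulus the equation reads
\[
dr=(2-r)\,dt+(r-1)(3-r)\circ dB^2\;,\qquad d\vartheta=dB^1\;.
\]
The annulus is invariant for piecewise linear drivers, and hence for $B$. Thus $\E\cos\vartheta_t=\exp(-t^{2H}/2)$. This tends to $0$, so $\cos\vartheta$ has mean zero in the stationary regime by Theorem~\ref{t:main}. We conclude that
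\[
\|\Law(X_t)-\Law(\bar X_0)\|_\TV\ge\tfrac12\exp(-t^{2H}/2)\;.
\]

\subsection{The case $H>\frac12$}

Let $\phi$ be smooth and even, with $|\phi'|\le1$ and $\phi(v)=|v|$ for $|v|\ge1$. Set $F(y,z)=\frac12(\phi(y+4z)-\phi(y-4z))$. Then $F$ is odd in $z$, satisfies $|F|\le|y|\wedge4|z|$, and equals $4z$ for $y\ge4|z|+1$. Consider $X=(Y,Z)$ given by
\[
dY=-Y\,dt+dB^1\;,\qquad dZ=\bigl(F(Y,Z)-Z\bigr)\,dt+\frac{dB^2}{1+3Z^2}\;.
\]
This system is elliptic, so that $A_{1,x}=\R^2$ for every $x$. It satisfies Assumption~\ref{a:basic}, since $\scal{x,V_0(x)}\le-|x|^2/2$. The idea is that $Z$ remembers its sign as long as $Y$ is large most of the time.

Let $X^\pm$ start from $(0,\pm z_0)$, where $z_0$ is a large constant fixed below. The two solutions have the same first component, so $Z^+\ge Z^-$. By the symmetry $z\mapsto-z$, the laws of $X^+_t$ and $X^-_t$ are at the same distance from that of $\bar X_0$. Therefore
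\begin{equation}\label{e:sign}
2\|\Law(X_t^+)-\Law(\bar X_0)\|_\TV\ge\P(Z_t^+>0)-\P(Z_t^->0)\ge\P(Z_t^-<0<Z_t^+)\;.
\end{equation}

\emph{A favourable event.} Write $\beta=2-2H$ and $O(w)_s=\int_0^se^{v-s}\,dw_v$. For a large constant $K_1$ and for large $t$, put
\[
a^2=K_1\frac{\log t}{(\log\log t)^\beta}\;,\qquad\ell=\tfrac14\log a\;,
\]
so that $a^2\ell^\beta\ge cK_1\log t$. Let $\mathcal K$ be the set of scalar paths $w$ such that $|O(w)_s|\le K\sqrt{\log(2+s)}$ for all $s\ge0$. The suprema of $|O(B^1)|$ over unit intervals have uniformly Gaussian tails, so we can fix $K$ such that $\P(B^1\in\mathcal K)\ge\frac34$.

Let $\mathcal K_t$ consist of those $w\in\mathcal K$ for which the set $\mathcal B(w)=\{s:|O(w)_s|>a/2\}$ has measure at most $\ell/9$ in each window $[j\ell,(j+1)\ell]$ with $0\le j\le t/\ell$. Since $\E\,dB^1_v\,dB^1_{v'}=H(2H-1)|v-v'|^{-\beta}\,dv\,dv'$, one has
\[
0\le\E\,O(B^1)_sO(B^1)_{s'}\le C(1+|s-s'|)^{-\beta}\;.
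\]
On $L^2$ of a window, the covariance operator of $O(B^1)$ thus has trace at most $C\ell$ and norm at most $C\ell^{1-\beta}$. If the condition fails in a window, then the $L^2$ norm of $O(B^1)$ on it exceeds $a\sqrt\ell/6$. By Gaussian concentration, this has probability at most $\exp(-ca^2\ell^\beta)$, which is less than $t^{-2}$ if $K_1$ is large. Hence $\P(B^1\in\mathcal K_t)\ge\frac12$.

Let $h_s=2a(s\wedge t)$ for $s\ge0$. Its squared Cameron--Martin norm is at most $Ca^2|\one_{[0,t]}|_\alpha^2=Ca^2t^\beta\le Cr_H(t)$. By \eqref{e:CM} and independence, the event
\[
\mathcal E=\{B^1-h\in\mathcal K_t,\ B^2\in\mathcal K\}
\]
has probability at least $e^{-Cr_H(t)}$. We show that $Z_t^+>0$ on $\mathcal E$. Since $\mathcal K=-\mathcal K$, we then also have $Z_t^-<0$ on $\mathcal E$, and the theorem follows from \eqref{e:sign}.

\emph{The sign is preserved.} We work on $\mathcal E$ and write $Z=Z^+$ and $\mathcal B=\mathcal B(B^1-h)$. For $s\le t$ we have $Y_s=O(B^1-h)_s+2a(1-e^{-s})$. Thus $Y_s\ge a/2$ for $s\in[1,t]\setminus\mathcal B$. Moreover, $\mathcal B$ does not meet $[0,2\log a]$ when $t$ is large.

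By the chain rule, $W=Z+Z^3-O(B^2)$ satisfies
\[
\dot W=AW+(A+1)\,O(B^2)\;,\qquad A=\frac{1+3Z^2}{1+Z^2}\Bigl(\frac{F(Y,Z)}Z-1\Bigr)\in[-15,9]\;,
\]
and $A\ge3$ whenever $Y\ge4|Z|+1$. Fix $z_0$ so large that
\[
W_0e^{2s-18}>e^{2s}\vee16K\sqrt{\log(2+s)}\qquad\text{for all }s\ge0\;.
\]
Let $\tau$ be the first time $s$ at which $W_s\le16K\sqrt{\log(2+s)}$, or $\tau=t$ if this does not happen before $t$. On $[0,\tau]$ we have $|O(B^2)|\le W/16$, so that $0<Z\le(2W)^{1/3}$ and $|(\log W)'-A|\le1$. If in addition $W\le a^{5/2}$, then $4Z+1\le a/2$ for large $t$. On $[0,\tau]$ we therefore have
\[
-16\le(\log W)'\le10\;,\qquad\text{and}\qquad(\log W)'_s\ge2\quad\text{if }s\ge1,\ s\notin\mathcal B,\ W_s\le a^{5/2}\;.
\]
It follows that $W_s\ge W_0e^{2s-18}$ until $W$ first reaches $a^{5/2}$, and that this happens at a time $s_1$ with $1\le s_1<\tau\wedge2\log a$.

Now let $s\in[s_1,\tau]$ be such that $W_s<a^{5/2}$, and let $v$ be the last time before $s$ at which $W_v=a^{5/2}$. Counting windows gives $|\mathcal B\cap[v,s]|\le(s-v+2\ell)/9$, so that
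\[
\log(W_s/W_v)\ge2(s-v)-18\,|\mathcal B\cap[v,s]|\ge-4\ell=-\log a\;.
\]
Thus $W\ge a^{3/2}$ on $[s_1,\tau]$. Since $a^{3/2}>16K\sqrt{\log(2+t)}$ for large $t$, we conclude that $\tau=t$ and $Z_t>0$.\qed

\appendix
\section{A technical lemma}

\begin{proof}[Proof of Lemma~\ref{l:bessel}]
Both inequalities are invariant under dilations, so we may take $\ell=1$. For $f$ and $g$ with disjoint supports, the scalar product associated with $|\cdot|_a$ is
\begin{equation}\label{e:kernel}
\scal{f,g}_a=c_a\iint f(s)\,g(s')\,|s-s'|^{-1-2a}\,ds\,ds'\;,
\end{equation}
with $c_0=0$. Let $\chi_k$ be translates of a smooth cutoff, equal to $1$ on $I_k$ and supported in its $\frac14$-neighbourhood $I_k'$. For smooth $\phi$,
\[
\Bigl|\int f_k\phi\Bigr|\le|f_k|_a\,|\chi_k\phi|_{-a}\le C|f_k|_a\,\|\phi\|_{C^1(I'_k)}\;.
\]
On $I_k'\times I'_{k+j}$ with $j\ge1$, the kernel in \eqref{e:kernel} and its derivatives up to order two are bounded by $C(j\Delta)^{-1-2a}$. Applying the last display in each variable gives
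\[
|\scal{f_k,f_{k+j}}_a|\le C|c_a|\,(j\Delta)^{-1-2a}\,|f_k|_a\,|f_{k+j}|_a\;.
\]
Summing over $k$ and $j$ proves the first bound.

For the second, let $g_k\in C_c^\infty$ satisfy $\sum_k|g_k|_a^2\le1$. By the first bound and \eqref{e:cut},
\[
\sum_k\int f\one_{I_k}g_k\le|f|_{-a}\,\Bigl|\sum_k\one_{I_k}g_k\Bigr|_a\le C\Lambda_a^{1/2}\,|f|_{-a}\;.
\]
By duality, the supremum of the left-hand side over such families is $(\sum_k|f\one_{I_k}|_{-a}^2)^{1/2}$.
\end{proof}

\end{document}
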